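\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\title{The range of the stationary Radon-Nikodym problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\var}{\operatorname{var}}
\newcommand{\Aff}{\operatorname{Aff}}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\bX}{\mathbf X}
\newcommand{\bB}{\mathbf B}
\renewcommand{\labelenumi}{(\roman{enumi})}

\begin{document}
\maketitle

\begin{abstract}
A continuous, strictly positive, normalized potential $g$ on a full shift defines a Radon-Nikodym problem on the tail equivalence relation. Its solutions form a Choquet simplex, on which the transpose of the Ruelle operator acts. We show that the systems so obtained are exactly the affine homeomorphisms of metrizable Choquet simplices which have zero topological entropy. In particular, every metrizable simplex is the set of $g$-measures of some $g$, and this happens with variations $n^{-1/2+o(1)}$, where the exponent is optimal. We also show that every ergodic automorphism of finite positive entropy is isomorphic to a unique $g$-measure on a finite alphabet. The cocycle can be chosen uniquely ergodic if and only if the automorphism has the Kolmogorov property.
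\end{abstract}

\section{Introduction}

The KMS states of a generalized gauge action on a Cuntz algebra are encoded by measures on the full shift with a prescribed Radon-Nikodym derivative. Renault \cite{ren} studies these measures in two steps. He first works on the tail equivalence relation, where the solutions are the states of a dimension group. He then passes to the groupoid of the shift, where they are eigenmeasures of the Ruelle operator. Under Walters' condition, each problem has exactly one solution. Our aim is to determine what can happen when the potential is merely continuous.

Let $A$ be a finite alphabet with at least two letters, and let $g$ be a continuous, strictly positive, normalized potential on the one-sided shift over $A$. The solutions of the first problem form a metrizable Choquet simplex $S_g$. The transpose of the Ruelle operator restricts to an affine homeomorphism $\alpha_g$ of $S_g$, whose fixed points are Keane's $g$-measures \cite{kea}. One may ask which pairs $(S_g,\alpha_g)$ occur and, when the solution is unique, which measure preserving systems it can define. We answer both questions.

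The answer to the first is Theorem~\ref{A}: \emph{an affine homeomorphism of a metrizable Choquet simplex is affinely conjugate to some $\alpha_g$ if and only if it has zero topological entropy.} Theorem~\ref{B} is a quantitative version. Every metrizable simplex occurs, with trivial action, for a potential with variations $n^{-1/2+o(1)}$. For $0<a\le 1/2$, the simplex of all probability measures on a subshift occurs with variations $n^{-a+o(1)}$ if and only if the subshift has at most $\exp(n^{1-2a+o(1)})$ words of length $n$.

The answer to the second is Theorem~\ref{C}, an analogue of the Jewett-Krieger theorem: \emph{every ergodic automorphism with entropy in $(0,\log|A|)$ is isomorphic to the natural extension of a unique $g$-measure, and $S_g$ can be made a single point if and only if the automorphism is Kolmogorov.} Thus uniform convergence of the iterates of the Ruelle operator implies the Kolmogorov property and the obvious entropy bounds, and puts no other restriction on the isomorphism class.

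Here is the earlier work. Johansson and \"Oberg \cite{jo1,jo2} proved that $S_g$ is a point when the variations are square summable. Berger, Conache, Johansson and \"Oberg \cite{bcjo} obtained a unique $g$-measure when $\limsup\sqrt n\,\var_n\log g<2$. The first example with several $g$-measures is due to Bramson and Kalikow \cite{bk}. Berger, Hoffman and Sidoravicius \cite{bhs} gave such examples with variations in $\ell^{2+\epsilon}$. These were used in \cite{bcjo} to construct a unique $g$-measure which is not weakly mixing, so that $\alpha_g$ can be non-trivial. Equilibrium states of arbitrary continuous potentials are known to be very flexible \cite{ip}, but in general they are not $g$-measures of a continuous positive $g$.

As for isomorphism classes, Kalikow \cite{kal90} found a $g$-measure which is Kolmogorov but not Bernoulli. Kalikow, Katznelson and Weiss \cite{kkw} showed that every system of zero entropy is a factor of a process with continuous conditional probabilities. Kalikow \cite{kal12} showed that a system of positive entropy with the weak Pinsker property is isomorphic to such a process on a \emph{countably infinite} alphabet. By Austin's theorem \cite{aus}, the weak Pinsker property always holds. To my knowledge the case of a finite alphabet was open, even without uniqueness.

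Both theorems rest on one construction. A hierarchy of levels passes information down from the remote past, each level addressing the next through a faint bias. This idea is due to Bramson and Kalikow. Rare patterns delimit the levels in \cite{bhs}, the transmission of a zero entropy system through noise appears in \cite{kkw}, and the use of the weak Pinsker property goes back to \cite{kal12}. In our construction the levels use disjoint sets of times and information flows in one direction only. This is what allows us to compute \emph{all} the solutions (Proposition~\ref{key}).

Section 2 fixes the notation and proves that $\alpha_g$ has zero entropy. Section 3 contains the construction. The simplex of solutions is treated in Section 4 and the isomorphism problem in Section 5. Section 6 gives applications to KMS states and transfer operators. An appendix contains the approximation of simplices that we need.

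\section{Stationary cocycles and their chains}

We assume that $A$ contains the letters $0$ and $1$. It is convenient to view a point of the one-sided shift as a past. Thus $X$ is the space of sequences $x=(\ldots,x_{-1},x_0)$ in $A$, the map $T$ deletes the last letter, and $xa$ denotes $x$ followed by $a$. A function on $X$ is \emph{local} if it depends on finitely many coordinates. We write $\var_nf$ for the supremum of $|f(x)-f(y)|$ over the pairs which have the same last $n$ letters. Functions carry the uniform norm and probability vectors the $\ell^1$ norm.

\begin{defn}
A \emph{$g$-function} is a continuous function $g>0$ on $X$ such that $\sum_ag(xa)=1$ for all $x$. Its Ruelle operator is $\cL f(x)=\sum_ag(xa)f(xa)$. Its cocycle on the tail relation is $D(x,y)=\prod_{i<n}g(T^ix)/g(T^iy)$, where $T^nx=T^ny$. We denote by $S_g$ the set of quasi-invariant probability measures with Radon-Nikodym derivative $D$.
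\end{defn}

By \cite{ren}, $S_g$ is a non-empty metrizable Choquet simplex, and it is the intersection of the sets $(\cL^*)^n\mathrm{Prob}(X)$. It is a point if and only if $\cL^nf$ converges uniformly to a constant for every $f\in C(X)$. The cocycle is then called \emph{uniquely ergodic}. Since $T_*\cL^*$ is the identity, $\cL^*$ restricts to an affine homeomorphism $\alpha_g$ of $S_g$. Its fixed points are the \emph{$g$-measures}.

A \emph{chain} is a process $(x_t)_{t\in\mathbb Z}$ such that $\PP(x_{t+1}=a\mid x_{\le t})=g(x_{\le t}a)$ for all $t$. The elements $\mu$ of $S_g$ are exactly the laws of $x_{\le0}$ for chains, and the law of $x_{\le t}$ is then $\alpha_g^t\mu$.

The following lemma is the multiplicative weights argument (cf. \cite{hr}). We write $H(P|Q)$ for relative entropy.

\begin{lem}\label{cover}
Let $Q$ be a probability on a finite set and let $f_1,\ldots,f_N$ be functions bounded by $1$. The set of vectors $(P(f_i))_i$ with $H(P|Q)\le V/2$ is covered by $\binom{2N+m}{m}$ balls of radius $\epsilon$ for the maximum norm, where $m=\lfloor V/\epsilon^2\rfloor$.
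\end{lem}

\begin{proof}
Put $Q_0=Q$. As long as some $f=\pm f_i$ satisfies $P(f)-Q_j(f)>\epsilon$, let $Q_{j+1}$ be proportional to $e^{\epsilon f}Q_j$. By Hoeffding's lemma,
$$H(P|Q_{j+1})-H(P|Q_j)=\log Q_j(e^{\epsilon f})-\epsilon P(f)<-\epsilon^2/2.$$
So the procedure stops after at most $m$ steps. The last $Q_j$ is determined by a multiset of at most $m$ of the $2N$ functions $\pm f_i$.
\end{proof}

\begin{prop}\label{obstruction}
Put $V_n=\sum_{k=1}^n(\var_k\log g)^2$. Let $F$ be a finite set of functions bounded by $1$ which depend on the last $\ell$ letters. For the pseudometric
$$\max\{|\alpha_g^t\mu(f)-\alpha_g^t\mu'(f)|:f\in F,\ \ell\le t\le n\},$$
a subset of $S_g$ whose points are more than $2\epsilon$ apart has at most $\binom{2|F|n+m}{m}$ elements, where $m=\lfloor V_n/\epsilon^2\rfloor$. In particular, $\alpha_g$ has zero topological entropy.
\end{prop}

\begin{proof}
Let $P_x$ be the law of the $n$ letters which follow the past $x$. After a common word of length $k-1$, the logarithm $Z$ of the ratio of the conditional laws for $P_x$ and $P_y$ is bounded by $r_k=\var_k\log g$. Under the first of these laws, Hoeffding's lemma gives $0=\log\E e^{-Z}\le-\E Z+r_k^2/2$. Hence $H(P_x|P_y)\le V_n/2$. By convexity, this remains true if $P_x$ is replaced by the law of $(x_1,\ldots,x_n)$ for any chain. Now apply Lemma~\ref{cover} to the functions $f(x_{\le t})$. Since $V_n=o(n)$, the bound is $e^{o(n)}$. The last assertion follows because local functions define the topology of $S_g$.
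\end{proof}

\section{Cascades}

Fix a strictly positive probability vector $\pi$ on $A$. Put
$$\kappa=\min_a\pi(a),\qquad q=\pi(1)/(\pi(0)+\pi(1)),$$
so that $\kappa\le q\le1-\kappa$. A \emph{noise} is a family of independent variables $\xi_t,U_t$, where $\xi_t$ has law $\pi$ and $U_t$ is uniform on $[0,1]$. The letter $C$ denotes constants which do not depend on the level $k$ introduced below.

\subsection{Slots}

In a sequence $x$, a time $t$ is a \emph{slot} if $x_{t-4}\ldots x_t$ is $00101$ or $00111$. Its \emph{bit} is $x_{t-1}$. No two occurrences of these words overlap, so changing bits does not change the set of slots. A bit stands between two $1$'s, so changing bits does not affect the occurrences of $0^\ell1$ or $10^\ell1$, $\ell\ge2$, either. The \emph{skeleton} $\omega$ of $x$ is obtained by setting all bits to $0$. Note that $\omega_t$ depends only on $x_{[t-3,t+1]}$.

A slot belongs to \emph{channel} $k\ge0$ if its five-letter word is preceded by $10^k$. A past is \emph{pending} if it ends in $0010$ or $0011$. Of two consecutive pasts, at most one is pending.

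Let $\theta:X\to(0,1)$ be continuous. We say that the slot $t$ \emph{obeys} $\theta$ if its bit is $1$ exactly when $U_t<\theta(x_{\le t-5})$. Define
$$w(x)=\begin{cases}\theta(T^5x)/q&\text{if $x$ ends in $00111$,}\\ (1-\theta(T^5x))/(1-q)&\text{if $x$ ends in $00101$,}\\ 1&\text{otherwise,}\end{cases}$$
and then
\begin{equation}\label{defg}
N(x)=\sum_a\pi(a)w(xa),\qquad g(xa)=\pi(a)\,w(xa)\,N(xa)/N(x).
\end{equation}

\begin{lem}\label{redraw}
Formula \eqref{defg} defines a $g$-function. Let $y$ be a past at time $s$ which is not pending. Append $\xi_{s+1},\xi_{s+2},\ldots$ to $y$, and reset the bits of the slots $t>s$, from left to right, so that they obey $\theta$. The resulting process has transition probabilities $g$.
\end{lem}

\begin{proof}
We have $N(x)=1$ unless $x$ is pending. If $x$ is pending, then $N(xa)=1$ for all $a$, and so $\sum_ag(xa)=1$. If $x$ ends in $001$, then $w(xa)=N(x)=1$ and
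$$\sum_a\pi(a)N(xa)=1+\pi(1)\sum_{b=0,1}\pi(b)\big(w(xb1)-1\big)=1.$$
In all other cases $g(xa)=\pi(a)$.

Stop the procedure at time $s+n+1$. It produces the word $u_1\ldots u_{n+1}$ with probability $\prod_i\pi(u_i)w(yu_1\ldots u_i)$, and later slots do not alter $u_1\ldots u_n$. Summing over $u_{n+1}$ and using $N(y)=1$, we get $\prod_{i\le n}g(yu_1\ldots u_i)$.
\end{proof}

\begin{rem}\label{uses}
We use the lemma in three ways.
\begin{enumerate}
\item Every chain can be realized by this procedure from a time as remote as we like. One starts at $s$ or, if the past at $s$ is pending, at $s+1$. We always use such a realization.
\item Conversely, suppose that $x$ has the same skeleton as a two-sided $\xi$ and that all its slots obey $\theta$. Suppose also that there is a filtration $(\mathcal H_t)$ such that the noise up to time $t$ and the bits of the slots up to $t$ are $\mathcal H_t$-measurable, while the noise after $t$ is independent of $\mathcal H_t$. Then $x$ is a chain. Indeed, the lemma applies conditionally at time $s$ or $s+1$, for every $s$.
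\item The same proof applies if the slot $t$ obeys a function $\theta_t$ depending on $t$. The transition probabilities are then uniformly close to $g$ when $\sup_t\|\theta_t-\theta\|$ is small.
\end{enumerate}
\end{rem}

\subsection{Packets}

In the next definition, $\Gamma$ is a large integer which depends only on $\pi$.

\begin{defn}\label{cascade}
A \emph{cascade} consists of a number $q_0\in(0,1)$ and, for each $k\ge1$, of positive integers $L_k\le W_k$, a finite set $J_k$ of \emph{labels}, and a \emph{rule} $P_k$. The rule assigns a probability vector $P_k(y,u)$ on $J_k$ to each $y\in J_{k+1}\times\{1,\ldots,L_{k+1}\}$ and each word $u\in A^{[-W_k,-L_k]}$. We require
\begin{equation}\label{scales}
L_{k+1}\ge\Gamma^{k+1}W_k,\qquad \epsilon_k:=\Gamma^k\,\frac{\log(2|J_k|)}{L_k}\le1,\qquad \epsilon_k\to0.
\end{equation}
\end{defn}

Given a cascade, put
$$n_k=\lfloor4^{-k}L_k\rfloor,\qquad m_k=\Big\lfloor\frac{\kappa^{k+6}}2\Big\lfloor\frac{n_k}{k+6}\Big\rfloor\Big\rfloor,\qquad \delta_k^2=\frac{8\log(2^k|J_k|)}{m_k}.$$
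Choose $\ell_k$ such that $\rho_k=\pi(0)^{\ell_k}\pi(1)$ lies in $[\kappa2^k/L_k,\,2^k/L_k]$. By \eqref{scales}, $L_k\ge\Gamma^k/2$. So we can fix $\Gamma$ such that, for every cascade and every $k$,
\begin{equation}\label{sizes}
2\le\ell_k\le n_k,\quad k+6\le n_k,\quad 20W_k\le n_{k+1},\quad m_k\ge4^k,\quad \delta_k\le\tfrac\kappa2\sqrt{\epsilon_k}.
\end{equation}

\begin{lem}\label{code}
There are words $\sigma_j\in\{-1,1\}^{m_k}$, $j\in J_k$, and a decoding map $\{0,1\}^{m_k}\to J_k$ with the following property. If $b_1,\ldots,b_{m_k}$ are independent and $\PP(b_i=1)=q+\delta_k\sigma_j(i)$, then $b$ is decoded as $j$ with probability at least $1-2^{-k}$.
\end{lem}

\begin{proof}
A Hamming ball of radius $m_k/4$ contains at most a fraction $e^{-m_k/8}\le1/|J_k|$ of all words. We can therefore choose the $\sigma_j$ greedily at mutual distances at least $m_k/4$. Decode by maximizing $\sum_i\sigma_j(i)(b_i-q)$. By Hoeffding's inequality, a given wrong label does at least as well as the right one with probability at most $e^{-\delta_k^2m_k/2}\le2^{-k}/|J_k|$.
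\end{proof}

For a probability vector $P$ on $J_k$, the \emph{encoding} of $P$ is the law of $b$ when $j$ is first drawn from $P$. Under this law, the conditional probability of a $1$ given the earlier bits lies in $[q-\delta_k,q+\delta_k]$.

A time $\tau$ is a \emph{$k$-marker} if $x_{\tau-\ell_k}\ldots x_\tau=0^{\ell_k}1$. Consider the slots $t\in(\tau,\tau+n_k]$ of channel $k$ for which $\tau$ is the last $k$-marker before $t$. The first $m_k$ of them, or all of them if there are fewer, form the \emph{packet} of $\tau$. It is \emph{complete} if it has $m_k$ elements. These notions depend only on the skeleton.

We next define the \emph{reading} $y_k(t)\in J_k\times\{1,\ldots,L_k\}$. Suppose that the last $k$-marker $\tau$ before $t$ satisfies $n_k<t-\tau\le L_k$ and has a complete packet. Then $y_k(t)=(j,t-\tau)$, where $j$ is decoded from the bits of this packet. Otherwise $y_k(t)$ is a fixed default value. The reading is a local function of $x_{\le t}$.

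We can now define $\theta$. Given $y\in X$, consider the last slot $t$ of the sequence $y\,00101$.
\begin{itemize}
\item If $t$ belongs to channel $0$, then $\theta(y)=q_0$.
\item If $t$ belongs to the packet of a $k$-marker $\tau$, then $\theta(y)$ is the conditional probability of a $1$, given the earlier bits of this packet, under the encoding of
\begin{equation}\label{rule}
P_k\big(y_{k+1}(\tau),\ \omega_{[\tau-W_k,\tau-L_k]}\big).
\end{equation}
\item Otherwise $\theta(y)=q$.
\end{itemize}

\begin{lem}\label{regular}
The function $\theta$ is continuous. The $g$-function \eqref{defg}, which we call the $g$-function of the cascade, satisfies
$$\var_{n+5}\log g\le C\sup\{\sqrt{\epsilon_k}:2L_{k+1}>n\}\qquad(n\ge1).$$
\end{lem}

\begin{proof}
Write $\theta=q+\sum_{k\ge0}\theta^k$, where $\theta^k$ is supported by the pasts which end in $10^k$. These supports are disjoint, and $\theta^0$ depends only on the last letter. For $k\ge1$ we have $|\theta^k|\le\delta_k$, and by \eqref{sizes} $\theta^k$ depends only on the last $2L_{k+1}$ letters. Hence $\var_n\theta\le2\sup\{\delta_k:2L_{k+1}>n\}$. Moreover $\theta$ stays away from $0$ and $1$. Given the last five letters of $x$, $\log g(x)$ is thus a Lipschitz function of $\theta(T^4x)$ and $\theta(T^5x)$.
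\end{proof}

\subsection{The chains of a cascade}

The bits of channel $k$ depend on the skeleton, on the variables $U_t$ of channel $k$ and on the bits of channel $k+1$. They do not depend on the lower channels. Condition on $\xi$, on the initial past, and on all the $U_t$ outside channel $k$. Then the bits of a complete packet are distributed according to the encoding of \eqref{rule}. By Lemma~\ref{code}:
\begin{equation}\label{decode}
\text{the conditional law of the decoded label is within $2^{1-k}$ of \eqref{rule}.}
\end{equation}

We also need processes \emph{driven at level $i$}. Here the noise is two-sided, and a probability vector on $J_i$ is prescribed for each time $\tau$. The packets of level $i$ use these vectors instead of \eqref{rule}. The slots of the channels above $i$ obey the constant $q$, and all other slots obey $\theta$. Such a process is defined by descending induction on the channel. Property \eqref{decode} holds for $k<i$, and for $k=i$ with the prescribed vector.

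Let $\tau_k$ be the last $k$-marker in $(-\infty,0]$. Let $G_k$ be the event that $-L_k\le\tau_k<-2n_k$ and that the packet of $\tau_k$ is complete. On $G_k$, let $j_k$ be the label decoded from this packet. Then
\begin{equation}\label{reading}
y_k(t)=(j_k,t-\tau_k)\qquad\text{for }-n_k\le t\le0.
\end{equation}

\begin{lem}\label{good}
We have $\PP(G_k^c)\le C2^{-k}$. The event $G_k\cap\{\tau_k=\tau\}$ depends only on $\xi_{[\tau-n_k,0]}$.
\end{lem}

\begin{proof}
The second assertion is clear from \eqref{sizes}. There is a marker in $[-2n_k,0]$ with probability at most $3n_k\rho_k\le3\cdot2^{-k}$.

The word $0^{\ell_k}1$ cannot overlap itself, so the events that two given times are markers are either independent or disjoint. The number of markers in $[-L_k,0]$ therefore has variance at most its mean. It vanishes with probability at most $1/(\rho_kL_k)\le2^{-k}/\kappa$.

Finally, cut $(\tau,\tau+n_k]$ into intervals of length $k+6$. Independently of each other and of $\xi_{\le\tau}$, they carry the word $10^k00101$ with probability at least $\kappa^{k+6}$. By Chebyshev's inequality, fewer than $m_k$ of them do so with probability at most $2/m_k$. The probability that this happens after some marker in $[-L_k,0)$ is at most $2\rho_kL_k/m_k\le2^{1-k}$.
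\end{proof}

Let $f$ be a local function, depending on $x_{[-r,0]}$. Let $H_k$ be the event that no slot in $[-r,1]$ has its word preceded by $0^k$. Then $\PP(H_k^c)\le(r+2)\pi(0)^k$.

\begin{lem}\label{local}
For large $k$ there are random variables $f_k(\tau,j)$, bounded by $\|f\|$, with the following properties. They depend only on the noise in $(-n_k,1]$, and they do not involve the $U_t$ of the channels $\ge k$. For every chain, and for every process driven at a level $i\ge k$,
$$f(x_{\le0})=f_k(\tau_k,j_k)\qquad\text{on }G_k\cap H_k.$$
\end{lem}

\begin{proof}
On $H_k$, the value of $f$ involves no bit of a channel $\ge k$. For $1\le l<k$, the bit of a slot $t$ of channel $l$ is determined by $\xi_{[t-2W_l,t]}$, by the $U$'s of its packet, and by $y_{l+1}$ at one time in $[t-n_l,t)$. The reading $y_l(t)$ is determined by $\xi_{[t-2L_l,t]}$ and by the bits of channel $l$ in $[t-L_l,t)$.

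Going up from level to level, we find that $f(x_{\le0})$ is determined by the noise outside the channels $\ge k$ and by the readings $y_k(t)$ with $t\le0$. Only times later than $-r-k-6-4\sum_{l<k}W_l$ are involved. By \eqref{sizes}, they exceed $-n_k$ for large $k$. Define $f_k(\tau,j)$ on $H_k$ by substituting $(j,t-\tau)$ for $y_k(t)$, and set it to $0$ off $H_k$. Then use \eqref{reading}.
\end{proof}

For $-L_k\le\tau<-2n_k$ and $j\in J_k$, put
$$Z_{\tau,j}=1_{G_k\cap\{\tau_k=\tau\}}\,f_k(\tau,j),\qquad c_k(\tau,j)=\E Z_{\tau,j}.$$
Note that $\sum_\tau\max_j|c_k(\tau,j)|\le\|f\|$. Let $\bar P_k(y)$ be the average of $P_k(y,\omega_{[-W_k,-L_k]})$ over the skeleton $\omega$ of a noise.

\begin{prop}\label{key}
For every chain and every local function $f$, as $k\to\infty$,
$$\E f(x_{\le0})=\sum_{\tau,j}\Lambda_{k,\tau}(j)\,c_k(\tau,j)+o(1),\qquad\text{where }\Lambda_{k,\tau}=\E\,\bar P_k(y_{k+1}(\tau)).$$
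The numbers $c_k(\tau,j)$ do not depend on the chain.
\end{prop}

\begin{proof}
Realize the chain from a time before $-3L_{k+1}$. By Lemmas~\ref{good} and \ref{local} and by \eqref{decode},
$$\E f(x_{\le0})=\sum_{\tau,j}\E\Big[Z_{\tau,j}\;P_k\big(y_{k+1}(\tau),\omega_{[\tau-W_k,\tau-L_k]}\big)(j)\Big]+o(1).$$
By \eqref{reading}, $y_{k+1}(\tau)$ agrees on $G_{k+1}$ with a function $\hat y(\tau)$ of $y_{k+1}(-n_{k+1})$. Substituting $\hat y(\tau)$ changes the sum by at most $2\|f\|\PP(G_{k+1}^c)$.

Now $\hat y(\tau)$ depends on the initial past and on the noise up to time $-n_{k+1}$. The skeleton word depends on the noise in $[\tau-W_k-3,\tau-L_k+1]$, and $Z_{\tau,j}$ on the noise in $[\tau-n_k,1]$. These three sets of times are disjoint, so the sum equals $\sum_{\tau,j}c_k(\tau,j)\,\E\bar P_k(\hat y(\tau))(j)$. Replacing $\hat y(\tau)$ by $y_{k+1}(\tau)$ again costs at most $2\|f\|\PP(G_{k+1}^c)$.
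\end{proof}

\section{The simplex of solutions}

In this section $\pi$ is uniform and $q_0=q$. Let $K$ be a metrizable Choquet simplex and let $\alpha$ be an affine homeomorphism of $K$. We denote by $\Aff(K)$ the space of continuous affine functions on $K$.

A \emph{pointed partition} of $K$ is a finite family of points $z_j\in K$ and of non-negative functions $e_j\in\Aff(K)$ with $\sum_je_j=1$. It defines the Markov operator $\Pi\varphi=\sum_j\varphi(z_j)e_j$ on $\Aff(K)$.

\begin{defn}
A \emph{resolution} of $(K,\alpha)$ is a sequence of integers $L_k$ and of pointed partitions $(z_{k,j},e_{k,j})_{j\in J_k}$, with operators $\Pi_k$, such that \eqref{scales} holds with $W_k=L_k$ and:
\begin{itemize}
\item[(R1)] $\sum_{j\in J_k}\|\Pi_{k+1}(e_{k,j}\circ\alpha^t)-e_{k,j}\circ\alpha^t\|\le2^{-k}$ for $0\le t\le L_{k+1}$;
\item[(R2)] $\max_{0\le t\le L_k}\|\Pi_k(\varphi\circ\alpha^t)-\varphi\circ\alpha^t\|\to0$ for every $\varphi\in\Aff(K)$.
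\end{itemize}
\end{defn}

Write $e_k(z)$ for the probability vector $(e_{k,j}(z))_j$. A resolution defines a cascade whose rules ignore the skeleton:
$$P_k((j,t),u)=e_k(\alpha^tz_{k+1,j}).$$
We say that a reading $y_k=(j,t)$ \emph{designates} the point $\alpha^tz_{k,j}$. The next proof is an approximate intertwining, in the manner of Elliott's classification of inductive limits.

\begin{prop}\label{realize}
Let $g$ be the $g$-function of this cascade. Then $(S_g,\alpha_g)$ is affinely conjugate to $(K,\alpha)$.
\end{prop}

\begin{proof}
For $z\in K$, let $x^{i,z}$ be the process driven at level $i$ by the vectors $e_i(\alpha^\tau z)$. Let $k\le i$. We claim that on $G_k\cap\ldots\cap G_i$ the conditional law $\lambda_k$ of $j_k$ given $\xi$ satisfies
\begin{equation}\label{law}
\|\lambda_k-e_k(\alpha^{\tau_k}z)\|\le6\cdot2^{-k}.
\end{equation}
For $k=i$ this follows from \eqref{decode}. For $k<i$, put $t=\tau_k-\tau_{k+1}$, so that $0<t\le L_{k+1}$. By \eqref{decode} and \eqref{reading}, $\lambda_k$ is within $2\cdot2^{-k}$ of
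$$\sum_j\lambda_{k+1}(j)\,e_k(\alpha^tz_{k+1,j}).$$
By descending induction, replacing $\lambda_{k+1}$ by $e_{k+1}(\alpha^{\tau_{k+1}}z)$ costs $3\cdot2^{-k}$. By (R1), the result is within $2^{-k}$ of $e_k(\alpha^{\tau_k}z)$. This proves \eqref{law}.

\emph{Construction of the map.} For a local function $f$, define $F_k\in\Aff(K)$ by
$$F_k(z)=\sum_{\tau,j}e_{k,j}(\alpha^\tau z)\,c_k(\tau,j).$$
Given $\xi$, the label $j_k$ is independent of the variables $f_k(\tau,j)$. Thus \eqref{law} and Lemmas~\ref{good} and \ref{local} give
$$\sup_{i\ge k}\ \sup_{z\in K}\big|\E f(x^{i,z}_{\le0})-F_k(z)\big|\longrightarrow0\qquad(k\to\infty).$$
Hence the law of $x^{i,z}_{\le0}$ converges, as $i\to\infty$, to a probability measure $\mu_z$, and $F_k(z)\to\mu_z(f)$ uniformly in $z$. So $z\mapsto\mu_z$ is continuous and affine.

The past $x^{i,z}_{\le-1}$ has the same law as $x^{i,\alpha^{-1}z}_{\le0}$. By Remark~\ref{uses}(iii), the transition probabilities of $x^{i,z}$ tend uniformly to $g$. Therefore $\mu_z=\cL^*\mu_{\alpha^{-1}z}$. It follows that $\mu_z\in S_g$ and that $\alpha_g\mu_z=\mu_{\alpha z}$.

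\emph{Injectivity.} Let $\varphi\in\Aff(K)$. Let $\varphi_k$ be the value of $\varphi$ at the point designated by $y_k(0)$; it is a local function on $X$. By \eqref{law}, uniformly in $i\ge k$,
$$\E\varphi_k(x^{i,z}_{\le0})=\E\big[1_{G_k}\,\Pi_k(\varphi\circ\alpha^{-\tau_k})(\alpha^{\tau_k}z)\big]+O(2^{-k}).$$
By (R2), $\mu_z(\varphi_k)\to\varphi(z)$. So $\mu_z$ determines $z$.

\emph{Surjectivity.} Let $\mu\in S_g$ and consider its chain. Let $\zeta_k$ be the random point designated by $y_{k+1}(0)$, and let $\bar\zeta_k\in K$ be the barycenter of its law. On $G_{k+1}$, the reading $y_{k+1}(\tau)$ designates $\alpha^\tau\zeta_k$ for $-L_k\le\tau\le0$. Since $e_k\circ\alpha^\tau$ is affine,
$$\|\Lambda_{k,\tau}-e_k(\alpha^\tau\bar\zeta_k)\|\le C2^{-k}.$$
Proposition~\ref{key} now gives $\mu(f)=F_k(\bar\zeta_k)+o(1)$ for every local $f$. Hence $\mu=\mu_z$ for any limit point $z$ of $(\bar\zeta_k)$.
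\end{proof}

\begin{thm}\label{A}
Let $A$ be a finite alphabet with at least two letters, and let $\alpha$ be an affine homeomorphism of a non-empty compact convex set $K$. The following conditions are equivalent.
\begin{enumerate}
\item There is a $g$-function over $A$ such that $(S_g,\alpha_g)$ is affinely conjugate to $(K,\alpha)$.
\item $K$ is a metrizable Choquet simplex and $\alpha$ has zero topological entropy.
\end{enumerate}
In that case $g$ can be chosen arbitrarily close to the constant $1/|A|$.
\end{thm}

\begin{proof}
$(i)\Rightarrow(ii)$ follows from Proposition~\ref{obstruction}.

$(ii)\Rightarrow(i)$ Let $(\psi_k)$ be a dense sequence in $\Aff(K)$ and let $0<\eta\le1$. We construct a resolution by induction, starting from a partition $J_0$ with one element. At step $k$, apply Lemma~\ref{few} to the functions $\psi_1,\ldots,\psi_k$ and $e_{k-1,j}$, $j\in J_{k-1}$, with accuracy $2^{-k}/|J_{k-1}|$. Take $L_k\ge\Gamma^kL_{k-1}$ so large that $\epsilon_k\le\eta/k$. Then (R1) holds, and (R2) holds by density. Apply Proposition~\ref{realize}. Finally, $\|\theta-q\|\le\sqrt\eta$.
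\end{proof}

Only a point can occur when $\var_ng=O(n^{-a})$ with $a>1/2$, by \cite{jo2}. The next theorem covers the remaining exponents. For a two-sided subshift $Z$ over a finite alphabet, let $p_Z(n)$ be the number of its words of length $n$. The shift acts on the simplex $\mathrm{Prob}(Z)$ of all probability measures on $Z$.

\begin{thm}\label{B}
Let $A$ be a finite alphabet with at least two letters.
\begin{enumerate}
\item For every metrizable Choquet simplex $K$, there is a $g$-function with $\var_ng\le n^{-1/2+o(1)}$ such that $S_g$ is affinely homeomorphic to $K$ and consists of $g$-measures.
\item Let $0<a\le1/2$ and let $Z$ be a subshift. There is a $g$-function with $\var_ng\le n^{-a+o(1)}$ such that $(S_g,\alpha_g)$ is affinely conjugate to $\mathrm{Prob}(Z)$ if and only if $\log p_Z(n)\le n^{1-2a+o(1)}$.
\end{enumerate}
\end{thm}

\begin{proof}
Take $L_k=\Gamma^{(k+1)^2}$. Then $\Gamma^k$ and $L_{k+1}/L_k$ are $L_k^{o(1)}$. If a resolution with these scales satisfies $\log|J_k|\le L_k^{1-2a+o(1)}$, then $\epsilon_k\le L_k^{-2a+o(1)}$, and Lemma~\ref{regular} gives $\var_ng\le n^{-a+o(1)}$.

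For $(i)$, let $\alpha$ be the identity. Use the partitions of Lemma~\ref{ll}, preceded by a trivial one, and repeat each of them long enough to have $|J_k|\le k$. Then the left-hand side of (R1) vanishes and (R2) holds.

For the sufficiency in $(ii)$, let $J_k$ be the set of words of $Z$ on $[-2L_k,2L_k]$. Let $e_{k,j}(\nu)$ be the $\nu$-measure of the cylinder $j$, and let $z_{k,j}$ be a Dirac measure in this cylinder. The operator $\Pi_k$ fixes the functions of the coordinates in $[-2L_k,2L_k]$, which gives (R1) and (R2). For the finitely many initial $k$ at which $\epsilon_k\le1$ may fail, use trivial partitions.

For the necessity, identify $Z$ with a subset of $S_g$. The sets $\{z\in Z:z_0=b\}$ are compact and disjoint. So there are a finite set $F$ of local functions and $\epsilon>0$ such that points of different sets are more than $2\epsilon$ apart on some $f\in F$. Proposition~\ref{obstruction} then gives
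$$\log p_Z(n-\ell)\le\epsilon^{-2}V_n\log(2|F|n+1),$$
and $V_n\le n^{1-2a+o(1)}$.
\end{proof}

\begin{rem}
In $(i)$ the variations belong to $\ell^p$ for all $p>2$ at once. The theorem is sharp only at the level of exponents. It does not determine what occurs at the exact order $n^{-1/2}$, which is the subject of a conjecture in \cite{bcjo}.
\end{rem}

\section{Unique solutions}

In this section a \emph{system} is an ergodic automorphism of a Lebesgue probability space, of finite entropy. Bernoulli shifts may be trivial. Besides Krieger's finite generator theorem and the Shannon-McMillan theorem, we use the following results.
\begin{itemize}
\item (Ornstein \cite{orn}) Factors of Bernoulli shifts are Bernoulli, and Bernoulli shifts of equal entropy are isomorphic.
\item (Thouvenot \cite{tho}) If $\bX$ is a system and $\bB$ is a Bernoulli shift of finite entropy, then every factor of $\bX\times\bB$ which contains $\bX$ is isomorphic to the product of $\bX$ and a Bernoulli shift.
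\item (Austin \cite{aus}) For every $\epsilon>0$, every system is isomorphic to the product of a Bernoulli shift and a system of entropy less than $\epsilon$.
\end{itemize}

\begin{thm}\label{C}
Let $\bX$ be a system with $0<h(\bX)<\log|A|$.
\begin{enumerate}
\item There is a $g$-function over $A$ which has a unique $g$-measure, whose natural extension is isomorphic to $\bX$.
\item One can choose $g$ in $(i)$ such that its cocycle is uniquely ergodic if and only if $\bX$ is Kolmogorov.
\end{enumerate}
\end{thm}

The entropy of a $g$-measure $\mu$ is $-\int\log g\,d\mu$. It is positive, and it is less than $\log|A|$ unless $g$ is constant. So the hypothesis excludes only the uniform Bernoulli shift, which is realized trivially.

If $S_g=\{\mu\}$, then $\mu$ has a trivial tail, because $\mu$ conditioned on a tail event belongs to $S_g$. This proves the necessity in $(ii)$. The natural extension of $T$ is the inverse of the time shift of the stationary chain. As our hypotheses are invariant under inversion, it suffices to realize $\bX$ as this time shift.

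\begin{lem}\label{K}
Let $\mathcal P$ be a finite partition of a Kolmogorov system and let $\eta>0$. Every factor $\mathcal G$ of sufficiently small entropy satisfies
$$\E\,\|\mathrm{law}(\mathcal P\mid\mathcal G)-\mathrm{law}(\mathcal P)\|\le\eta.$$
\end{lem}

\begin{proof}
If $S$ is the automorphism, then $H(\mathcal P\mid\mathcal G)\ge h(S^n,\mathcal P)-n\,h(\mathcal G)$ for every $n$. By the triviality of the tail, $h(S^n,\mathcal P)\to H(\mathcal P)$. So the mutual information of $\mathcal P$ and $\mathcal G$ tends to $0$ with $h(\mathcal G)$. Conclude with Pinsker's inequality.
\end{proof}

\subsection{The cascade of a system}

We first choose $\pi$. Let $\theta$ equal $q_0$ on channel $0$ and $q$ elsewhere. The corresponding $g$ is local, so it has a unique $g$-measure. Its chain consists of the skeleton of a noise, filled with independent bits. Its entropy is therefore
$$H(\pi)-\gamma\,(H(q)-H(q_0)),$$
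where $\gamma>0$ is the frequency of channel $0$ and $H(q)$ is the binary entropy. Take a strictly positive vector of entropy $h(\bX)$ and move it slightly towards the uniform one. This gives $\pi$ and $q_*\in(0,q)$ such that the entropy above exceeds $h(\bX)$ for $q_0=q$ and is less than $h(\bX)$ for $q_0=q_*$.

If $g$-functions converge uniformly to $g$, the limit points of their measures are $g$-measures. Hence there is $\epsilon_0\in(0,1]$ such that the same two inequalities hold for all $g$-measures of all cascades with $\sup_k\epsilon_k\le\epsilon_0$.

Let $\Sigma$ be the skeleton process of a noise. It is a non-trivial factor of a Bernoulli shift. By Ornstein's theorems we can write $\Sigma=\prod_{k\ge1}\Sigma_k$, where $\Sigma_k$ is Bernoulli of entropy $2^{-k}h(\Sigma)$. Choose $h_k>0$ such that
$$h_k<2^{-k}h(\Sigma),\qquad 6\Gamma^kh_k\le4^{-k}\epsilon_0.$$

We construct by induction splittings $\bX=\bB_0\times\bX_1$ and $\bX_k=\bB_k\times\bX_{k+1}$, with $\bB_k$ Bernoulli and $h(\bX_k)<h_k$. Let $a^k=(a^k_t)$ and $\beta^k=(\beta^k_t)$ be finite-valued processes which generate $\bX_k$ and $\bB_k$. We also construct radii $R_k$, and we denote by $\nu_k$ the law of $a^k_{[-R_k,R_k]}$. Start with $\bX_1$, given by Austin's theorem, and with $R_1=0$, $W_0=1$. Step $k$ has three parts.

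\emph{(a) The labels.} Take $L_k\ge\max(R_k,\Gamma^kW_{k-1})$ large. By the Shannon-McMillan theorem and the pointwise ergodic theorem, there is a set $\mathcal T_k$ of at most $e^{5h_kL_k}$ words with the following properties. It contains $a^k_{[-2L_k,2L_k]}$ with probability at least $1-2^{-k}$. In each of its words, any $n_k$ consecutive subwords of length $2R_k+1$ have an empirical distribution within $2^{-k}$ of $\nu_k$.

Let $J_k$ be the set of subwords of length $3L_k+1$ of the words of $\mathcal T_k$, indexed by $[-L_k,2L_k]$. For large $L_k$ we have $\log(2|J_k|)\le6h_kL_k$. So $\epsilon_k\le4^{-k}\epsilon_0$ and $\delta_k\le2^{-k}$. Let $\iota_k$ be a retraction from all words of length $3L_k+1$ onto $J_k$. The \emph{view} of a reading $y_k=(j,t)$ is the subword of $j$ on $[t-R_k,t+R_k]$. Put
$$Y_k(t)=a^k_{[t-L_k,t+2L_k]},\qquad \eta_k=4^{-k}/L_k.$$

\emph{(b) The splitting.} Split $\bX_k=\bB_k\times\bX_{k+1}$ with $h(\bX_{k+1})<h_{k+1}$. If $\bX$ is Kolmogorov, so is $\bX_k$. In that case, take $h(\bX_{k+1})$ so small that Lemma~\ref{K} applies to $Y_k(0)$ with $\eta=\eta_k$. Since $h(\bB_k)<h(\Sigma_k)$, we can write $\Sigma_k=\bB_k\times\bB_k'$ with $\bB'_k$ Bernoulli. Let $\tilde\beta^k(\omega)$ be the resulting copy of the process $\beta^k$ in $\Sigma$.

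\emph{(c) The rule.} Take $R=R_{k+1}$ so large that:
\begin{itemize}
\item outside an event of probability $\eta_k$, $Y_k(0)$ is a function of $\beta^k_{[-R,R]}$ and $a^{k+1}_{[-R,R]}$;
\item outside an event of probability $2^{-k}$, $a^1_0$ is a function of the processes $\beta^1,\ldots,\beta^k$ and of $a^{k+1}_{[-R,R]}$.
\end{itemize}
The word $\tilde\beta^k(\omega)_{[-R,R]}$ agrees with a local function of $\omega$ outside an event of probability $\eta_k$. So there are a delay $d_k$ and an integer $W_k\ge L_k$ such that $\tilde\beta^k(\omega)_{[-R-d_k,R-d_k]}$ agrees with a function of $\omega_{[-W_k,-L_k]}$ outside such an event. Call a joining of $\Sigma$ and $\bX_k$ \emph{matched} if $\beta^k_t=\tilde\beta^k(\omega)_{t-d_k}$ for all $t$. By composition we get a map $\Psi_k$ such that, in every matched joining,
\begin{equation}\label{psi}
\PP\Big(\Psi_k\big(a^{k+1}_{[-R,R]},\,\omega_{[-W_k,-L_k]}\big)\ne Y_k(0)\Big)\le2^{1-k}/L_k.
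\end{equation}
In fact the left-hand side is at most $2\eta_k$.

In the Kolmogorov case we modify $\Psi_k$. Let $\lambda_k(v)$ be the law of $\Psi_k(v,\omega_{[-W_k,-L_k]})$. There is a matched joining in which $\omega$ is independent of $\bX_{k+1}$. Using it and (b), we get
$$\sum_v\nu_{k+1}(v)\,\|\lambda_k(v)-\mathrm{law}(Y_k(0))\|\le5\eta_k.$$
So the words $v$ for which this norm exceeds $5\cdot2^{-k}$ have $\nu_{k+1}$-measure at most $2^{-k}/L_k$. For these $v$, replace $\Psi_k(v,\cdot)$ by $\Psi_k(v_0,\cdot)$, where $v_0$ is not among them. Then \eqref{psi} still holds, and
\begin{equation}\label{forget}
\|\lambda_k(v)-\mathrm{law}(Y_k(0))\|\le5\cdot2^{-k}\qquad\text{for every }v.
\end{equation}

In all cases, let $P_k(y,u)$ be the point mass at $\iota_k\Psi_k(v,u)$, where $v$ is the view of $y$. This completes the induction. For each $q_0\in[q_*,q]$ we obtain a cascade; let $g$ be its $g$-function.

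\subsection{Uniqueness and isomorphism}

\begin{lem}\label{unique}
There is only one $g$-measure. If $\bX$ is Kolmogorov, then $S_g$ is a point.
\end{lem}

\begin{proof}
The vector $\bar P_k(y)$ depends only on the view of $y$. For a stationary chain, the law of the view of $y_{k+1}(t)$ does not depend on $t$. On $G_{k+1}$, the views at the times $t\in(-n_{k+1},0]$ are consecutive subwords of a single label. By (a), their empirical distribution is within $2^{-k}$ of $\nu_{k+1}$. Taking expectations, we see that the law of the view is within $C2^{-k}$ of $\nu_{k+1}$.

Thus all the $\Lambda_{k,\tau}$ are within $C2^{-k}$ of a vector which does not depend on the stationary chain. By Proposition~\ref{key}, any two $g$-measures agree on local functions. In the Kolmogorov case, \eqref{forget} gives the same conclusion for all chains.
\end{proof}

\begin{lem}\label{iso}
The stationary chain is isomorphic to the product of $\bX_1$ and a Bernoulli shift.
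\end{lem}

\begin{proof}
Start from $\bX_1\times\prod_{k\ge1}\bB_k'$. The processes $\beta^k$ and the systems $\bB_k'$ are all independent. Together they define a skeleton process $\omega$, with the law of $\Sigma$, such that $\beta^k_t=\tilde\beta^k(\omega)_{t-d_k}$ for all $k$ and $t$. Adjoin independent bits with parameter $q$, to complete $\omega$ into an i.i.d.\ process $\xi$. Adjoin also an independent process $U$. Let $\mathcal G_k$ be the $\sigma$-algebra of $\bX_k$. Let $x^{(k)}$ be the process driven at level $k$ by the point masses at $\iota_kY_k(\tau)$.

\emph{Convergence.} Let $E_k$ be the event that all of the following hold:
\begin{itemize}
\item $G_k$ and $G_{k+1}$ occur;
\item $a^{k+1}_{[-2L_{k+1},2L_{k+1}]}\in\mathcal T_{k+1}$;
\item in $x^{(k+1)}$, the packet of $\tau_{k+1}$ is decoded correctly;
\item the error in \eqref{psi} does not occur at any of the times in $[-L_k,0)$.
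\end{itemize}
By Lemmas~\ref{code} and \ref{good}, by (a) and by \eqref{psi}, $\PP(E_k^c)\le C2^{-k}$.

On $E_k$, the label $j_{k+1}$ of $x^{(k+1)}$ is $Y_{k+1}(\tau_{k+1})$. The packet of $\tau_k$ therefore encodes $\iota_kY_k(\tau_k)$ in both $x^{(k)}$ and $x^{(k+1)}$. The noise being the same, the two processes have the same $j_k$. By Lemma~\ref{local} and the Borel-Cantelli lemma, each coordinate of $x^{(k)}$ is almost surely eventually constant.

The limit $x$ is a stationary process with skeleton $\omega$. Its slots obey $\theta$, since $\theta$ is local on each channel. On $G_l\cap G_{l+1}$, the label $j_l$ is a function of $j_{l+1}$ and of the noise. It follows that on $\bigcap_{i\ge k}E_i$ the processes $x^{(i)}$, $i>k$, and $x$ all have the same $j_{k+1}$. Hence in $x$,
\begin{equation}\label{view}
\PP\Big(\text{the view of $y_{k+1}(0)$ is }a^{k+1}_{[-R_{k+1},R_{k+1}]}\Big)\ge1-C2^{-k}.
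\end{equation}

\emph{The process $x$ is a chain.} Let $\mathcal H_t$ be the intersection over $k$ of the completed $\sigma$-algebras $\mathcal G_k\vee\sigma(\xi_{\le t},U_{\le t})$. The $\mathcal G_k$ decrease, so the bits of the slots of $x$ up to time $t$ are $\mathcal H_t$-measurable. The process $U$ is independent of $\xi$ and $\bX_1$. Therefore, for all $k$ and $n$,
$$H(\xi_{(t,t+n]}\mid\mathcal H_t)\ge H(\xi_{(t,t+n]}\mid\xi_{\le t},\mathcal G_k)\ge n\big(H(\pi)-h(\bX_k)\big).$$
Letting $k\to\infty$, we find that $\xi_{>t}$ is independent of $\mathcal H_t$. Moreover $U_{>t}$ is independent of $\xi$, $\bX_1$ and $U_{\le t}$. By Remark~\ref{uses}(ii), $x$ is a chain. It is the unique stationary one.

\emph{Identification.} The process $x$ determines $\omega$, hence all the $\beta^k$. By \eqref{view} and the second condition on $R_{k+1}$, it determines $a^1_0$. So the factor generated by $x$ contains $\bX_1$.

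On the other hand, the rules are point masses, so $\theta$ takes only the values $q_0$, $q$ and $q\pm\delta_k$. These cut $[0,1]$ into a partition of finite entropy, because $\delta_k\le2^{-k}$. The process $x$ is a function of $\bX_1$, of $\prod\bB'_k$, and of the atoms of this partition which contain the $U_t$. It is thus a factor of the product of $\bX_1$ and a Bernoulli shift of finite entropy. Thouvenot's theorem applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
The function $\log g$ depends continuously on $q_0\in[q_*,q]$. By Lemma~\ref{unique}, so do the $g$-measure and its entropy. By the choice of $\epsilon_0$, this entropy equals $h(\bX)$ for some $q_0$. For this value, Lemma~\ref{iso} and Ornstein's theorem show that the stationary chain is isomorphic to $\bX_1\times\bB_0=\bX$. Lemma~\ref{unique} gives the remaining assertions.
\end{proof}

\section{Application to KMS states and transfer operators}

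Let $d=|A|$. We view $C(X)$ as the diagonal of the Cuntz algebra $\mathcal O_d$, with generators $s_a$. A $g$-function defines the generalized gauge action $s_a\mapsto g^{-it}s_a$. Since $-\log g>0$, this action has KMS states only at inverse temperature $1$, and they correspond affinely and homeomorphically to the $g$-measures \cite{exe,kr}. The KMS states at inverse temperature $1$ of its restriction to the UHF core correspond to $S_g$ (\cite{book}, Section II.5). Theorem~\ref{B} therefore has the following consequence.

\begin{cor}
For every $d\ge2$, every metrizable Choquet simplex is the simplex of all KMS states of a generalized gauge action on $\mathcal O_d$. The potential can be chosen strictly positive, with variations at most $n^{-1/2+o(1)}$.
\end{cor}

Glasner and Weiss \cite{gw} proved that a homeomorphism of a compact metric space $Z$ has zero topological entropy if and only if the induced map of $\mathrm{Prob}(Z)$ does. So Theorem~\ref{A} gives:

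\begin{cor}
A homeomorphism of a compact metric space is conjugate to the action of some $\alpha_g$ on the set of extreme points of $S_g$, this set being closed, if and only if it has zero topological entropy.
\end{cor}

Renault \cite{ren} deduces the uniqueness of the eigenmeasure of $\cL^*$ from the unique ergodicity of the cocycle. The corollary measures how far the converse is from being true. Every uniquely ergodic system of zero entropy can be hidden behind a unique $g$-measure. The example of \cite{bcjo} fails to be weakly mixing. The next one shows that convergence of the iterates can fail even when the $g$-measure is exact.

\begin{ex}
Let $Z$ be the subshift of $\{0,1\}^{\mathbb Z}$ which consists of the sequences with at most one $1$. Theorem~\ref{B} gives a $g$-function with variations at most $n^{-1/2+o(1)}$ such that $S_g\cong\mathrm{Prob}(Z)$. The only fixed point is the Dirac measure at the zero sequence, and it is extreme. So the $g$-measure is unique and has a trivial tail. Nevertheless $S_g$ is infinite-dimensional, and $\cL^nf$ fails to converge uniformly for some $f\in C(X)$.
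\end{ex}

Finally, Theorem~\ref{C} can be read as a converse to the convergence part of the Perron-Frobenius-Ruelle theorem.

\begin{cor}
Let $\bX$ be a system with $0<h(\bX)<\log|A|$. Then $\bX$ is Kolmogorov if and only if it is the natural extension of a $g$-measure $\mu$ over $A$ such that $\cL^nf\to\mu(f)$ uniformly for every $f\in C(X)$.
\end{cor}

\appendix
\section{Finite approximations of a simplex}

Let $K$ be a metrizable Choquet simplex. By a theorem of Lazar and Lindenstrauss \cite{ll}, $K$ is the projective limit of a sequence of finite-dimensional simplices $\Delta_i$ under surjective affine maps.

\begin{lem}\label{ll}
There are pointed partitions of $K$ whose operators $\Pi^{(i)}$ are projections onto an increasing sequence of subspaces with dense union in $\Aff(K)$. In particular, $\Pi^{(i)}\varphi\to\varphi$ for every $\varphi\in\Aff(K)$.
\end{lem}

\begin{proof}
The map $K\to\Delta_i$ is onto. Let the $e_j$ be the barycentric coordinates of $\Delta_i$, pulled back to $K$, and let $z_j$ be a point above the $j$-th vertex. Then $\Pi^{(i)}$ is a projection of norm $1$ onto the copy of $\Aff(\Delta_i)$. These copies increase and their union is dense.
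\end{proof}

\begin{lem}\label{few}
Let $\alpha$ be an affine homeomorphism of $K$ with zero topological entropy. Let $F\subset\Aff(K)$ be finite and let $\epsilon>0$. For each $L$ there is a pointed partition, with $e^{o(L)}$ elements as $L\to\infty$, such that
$$\|\Pi(\varphi\circ\alpha^t)-\varphi\circ\alpha^t\|\le\epsilon\qquad(\varphi\in F,\ 0\le t\le L).$$
\end{lem}

\begin{proof}
Given $L$, Lemma~\ref{ll} provides a pointed partition with error at most $\epsilon/2$, but with no control on its size. Since the entropy is zero, $K$ has an $\epsilon/2$-net with $e^{o(L)}$ points for the pseudometric
$$\max\{|\varphi(\alpha^tz)-\varphi(\alpha^tz')|:\varphi\in F,\ 0\le t\le L\}.$$
Move each $z_j$ to a point of the net within distance $\epsilon/2$. Then add up the functions $e_j$ whose points now coincide.
\end{proof}

\end{document}
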